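\documentclass[10pt]{article}

\usepackage{amssymb}
\usepackage[intlimits]{amsmath}
\usepackage{theorem}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{them}[prop]{Theorem}
\theorembodyfont{\upshape}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}%
            {\nolinebreak $\Box$ \end{trivlist}}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\ww}{{\mathfrak w}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}{\operatorname{cl}}
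\newcommand{\gv}{\operatorname{gv}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\BG}{B\overline{\Gamma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Central Extensions of Diffeomorphism Groups\\ and the Haefliger Stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We classify the $S^1$-gerbes over the stack of flat bundles with a given closed
fiber, or equivalently the central extensions of a group of $C^\infty$
diffeomorphisms regarded as a discrete group. In dimension at least two they all
come from topology. For the circle they come from the Euler class and the
Bott--Virasoro cocycle. In particular, we prove that the Haefliger space $\BG_n$
is $(n+2)$-connected for $n\geq2$, which settles the Haefliger--Thurston
conjecture in codimension two. We also prove that the Godbillon--Vey invariant
is an isomorphism $\pi_3(\BG_1)\to\rr$, so that it classifies codimension one
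foliations of $3$-manifolds up to cobordism. The proof combines a Nash--Moser
iteration on relations with a procedure for summing rapidly convergent series of
cycles.
\end{abstract}

\tableofcontents

\section{Introduction}

Haefliger used the groupoid $\Gamma_n\rightrightarrows\rr^n$ of germs of local
diffeomorphisms to give foliations of codimension $n$ a classifying space
\cite{Haefliger}. The stack presented by $\Gamma_n$ is one of the oldest
examples of a differentiable stack. A close relative is the stack of flat
bundles with a given fiber $M$. It is presented by $\Diff(M)^\delta$, the
diffeomorphism group with the discrete topology. Neither stack is separated, and
their cohomology is poorly understood even in low degrees.

Behrend and Xu \cite{BX} identified $S^1$-gerbes over a differentiable stack with
Morita equivalence classes of groupoid central extensions. They described such
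extensions by curvature data, and investigated when an infinitesimal central
extension comes from a global one. Their prequantization theorem rests on a
vanishing hypothesis which is automatic for proper groupoids. For the stacks
above, the converse question is the difficult one: are there central extensions
which are seen neither by topology nor by the Lie algebra? For a finite
dimensional group made discrete there are many; for $SL_m(\rr)$ they are
measured by $K_2(\rr)$. The purpose of this paper is to show that for
diffeomorphism groups there are none.

Let $\Diff_c(M)$ be the group of compactly supported $C^\infty$ diffeomorphisms
of $M$. The homotopy fiber of $B\Diff_c(M)^\delta\to B\Diff_c(M)$ is denoted by
$\Bb\Diff_c(M)$, and that of $B\Gamma_n\to BO(n)$ by $\BG_n$. Our main result,
Theorem~\ref{thm:main}, is that
\begin{equation}\label{eq:main}
H_2\big(\Bb\Diff_c(\rr^n),\zz\big)\cong\pi_{n+2}(\BG_n)\cong
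\begin{cases}\rr&\text{if }n=1,\\ 0&\text{if }n\geq2.\end{cases}
\end{equation}
The first isomorphism is due to Mather and Thurston. For $n=1$ the second is
given by the Godbillon--Vey invariant. It follows that for a closed manifold $M$
of dimension at least two, the universal cover of $\Diff(M)_0$ is its universal
central extension as an abstract group, and that the $S^1$-gerbes over the stack
of flat $M$-bundles are classified by $H^2(B\Diff(M),\rr/\zz)$. For the circle,
the universal central extension is the simply connected Bott--Virasoro group.

Both cases of \eqref{eq:main} answer questions from the early 1970s. Haefliger
proved that $\BG_n$ is $n$-connected \cite{Haefliger}. Mather \cite{Mather73}
and Thurston \cite{Th74a} improved this to $(n+1)$-connected, and the
Haefliger--Thurston conjecture asserts that $\BG_n$ is $2n$-connected; see
\cite{Nariman} for a recent account. Thus \eqref{eq:main} proves the conjecture
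for $n=2$, and its first open case for every $n\geq3$. One consequence is that
every $3$-plane field on a closed manifold is homotopic to a foliation. For
$n=1$, Thurston showed that the Godbillon--Vey invariant
$\pi_3(\BG_1)\to\rr$ is onto \cite{Th72}. Its injectivity is the problem whether
this number is the only cobordism invariant of a foliated $3$-manifold
\cite{Ghys}.

Much more is known in low regularity. Mather proved that the group of compactly
supported homeomorphisms of $\rr^n$ is acyclic \cite{Mather71}. Tsuboi obtained
further connectivity for $C^r$ foliations when $r$ is small compared to $n$
\cite{Ts85}, and contractibility for $r=1$ \cite{Ts89}. In the smooth category,
particular $2$-cycles were shown to bound by Sergeraert \cite{Sergeraert} and
Tsuboi \cite{Ts81}. Tsuboi also characterized the vanishing of the
Godbillon--Vey invariant by approximation with null-cobordant foliations of
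lower regularity \cite{Ts95}. As far as we know, no group $\pi_k(\BG_n)$ with
$k\geq n+2$ had been determined in the $C^\infty$ case.

Our method is as follows. A $2$-cycle is a relation $\prod[f_i,g_i]=\id$. If the
$f_i$ and $g_i$ are diffeomorphisms of a torus, at distance $\eps$ from the
identity, then the leading term of the relation is a $2$-cycle of the Lie
algebra of vector fields. When this cycle bounds, commutator calculus replaces
the relation by a longer one whose entries have size $\eps^{6/5}$. The length
grows more slowly than any power of $1/\eps$. Iterating, we write the original
cycle as the boundary of an infinite series of simplices which tend to the
identity faster than any power of their index. We then put these simplices on
disjoint strips, accumulating on a hypersurface, where they assemble into
finitely many smooth diffeomorphisms. The faces which ought to cancel now lie in
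different strips. The key point is that three fixed smooth diffeomorphisms
suffice to transport all of them to one another.

Several ingredients are borrowed. Infinite repetition on disjoint supports goes
back to \cite{Mather71}, and infinite compositions of smooth cycles appear in
\cite{Ts81}. Flattening by a logarithmic coordinate is used in \cite{Ts84}. The
passage between periodic and compactly supported diffeomorphisms is modeled on
\cite{Mather73,Mather74}. The iteration follows the pattern of \cite{Moser}, and
the use of two copies of $SL_2$ in Section~\ref{sec:class} comes from
\cite{Th72}. The new steps are the rearrangement of infinite sums in
Section~\ref{sec:sum} and the iteration on relations in Section~\ref{sec:newton}.
We do not prove the Haefliger--Thurston conjecture in the degrees
$n+3,\dots,2n$.

\section{Homology of Diffeomorphism Groups}

In this section we fix notation and explain how relations between
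diffeomorphisms close to the identity give homology classes. All maps are
$C^\infty$ unless stated otherwise, and homology has integer coefficients.

\subsection{Groups and norms}

Fix $n\geq1$ and write $x=(x_1,x')\in\rr\times\rr^{n-1}$. Let
$Y=\rr\times T^{n-1}$, where $T^{n-1}=\rr^{n-1}/\zz^{n-1}$. For
$u:\rr^n\to\rr^n$ put $\|u\|_r=\max_{k\leq r}\sup|D^ku|$. Let $D$ be the group
of diffeomorphisms $f=\id+u$ of $\rr^n$ such that $u$ is $\zz^{n-1}$-periodic in
$x'$ and all norms of $f-\id$ and $f^{-1}-\id$ are finite. We write $\|f\|_r$
for $\|u\|_r$. A {\em neighborhood of the identity} is a set containing some
$\{\|f\|_r\leq\theta\}$ with $\theta>0$.

Let $D_T\subset D$ be the subgroup where $u$ is $\zz^n$-periodic. For a compact
interval $J$, let $D_J$ be the subgroup where $u$ vanishes for $x_1\notin J$.
The union $D_c$ of the $D_J$ is a subgroup of $\Diff_c(Y)$. We denote by $\tau$
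the conjugation by the unit translation in $x_1$. If $J\subset(0,1)$, then
$g\mapsto g^\per=\prod_{k\in\zz}\tau^k(g)$ is a homomorphism $D_J\to D_T$.

Our conventions are $[f,g]=fgf^{-1}g^{-1}$, ${}^fg=fgf^{-1}$ and $g^f=f^{-1}gf$.
For vector fields, $[u,v]=Du\cdot v-Dv\cdot u$. Constants $C$ and $C_r$ depend
only on $n$ and $r$, unless stated otherwise.

\begin{lem}\label{lem:est}
(i) $\|u\|_k\leq C_r\|u\|_0^{1-k/r}\|u\|_r^{k/r}$ for $k\leq r$.

(ii) If $\sum_i\|g_i\|_1\leq\frac12$, then
$\|g_1^{\pm1}\cdots g_m^{\pm1}\|_r\leq C_r\sum_i\|g_i\|_r$, whatever $m$ is.

(iii) If $\|u\|_1\leq\frac12$, then $\|\exp u\|_r\leq C_r\|u\|_r$ and
$\|\exp(-u)\circ(\id+u)\|_0\leq C\|u\|_1^2$.

(iv) If $f=\id+u$ and $g=\id+v$ with $\|u\|_2,\|v\|_2\leq\frac12$, then
\begin{gather*}
\|(fg-\id)-u-v\|_0\leq\|u\|_1\|v\|_0,\qquad \|[f,g]\|_0\leq2\|u\|_1\|v\|_1,\\
\|([f,g]-\id)-[u,v]\|_0\leq C\|u\|_2\|v\|_2(\|u\|_2+\|v\|_2).
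\end{gather*}
\end{lem}
\begin{pf}
These are the usual tame estimates; see \cite[Appendix A]{Hormander}. Part (i)
and the chain rule give (iii), the bound $\|g^{-1}\|_r\leq C_r\|g\|_r$, and
$$\|fg\|_r\leq\|f\|_r+\|g\|_r+C_r\big(\|f\|_1\|g\|_r+\|f\|_r\|g\|_1\big)$$
for $\|f\|_1,\|g\|_1\leq2$. Since $1+\|fg\|_1\leq(1+\|f\|_1)(1+\|g\|_1)$, the
partial products in (ii) have $C^1$-norm at most $2$. Then (ii) follows by
induction, because $\prod_i(1+C_r\|g_i\|_1)$ is bounded independently of $m$.
Part (iv) is Taylor's formula, together with $[f,g]-\id=(fg-gf)\circ(gf)^{-1}$.
\end{pf}

\subsection{Small chains}

We use the model of $\Bb\Diff_c(M)$ whose $p$-simplices are the smooth maps
$\Delta^p\to\Diff_c(M)$ modulo right translation. Open embeddings induce maps
between these spaces, and isotopic embeddings induce the same map in homology.
In particular, the identity component of $\Diff_c(M)$ acts trivially on homology
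by conjugation. We recall the following result \cite{Mather73,Th74a}; proofs are
also given in \cite{McDuff,Meigniez}.

\begin{them}[Mather, Thurston]\label{thm:MT}
The space $\BG_n$ is $(n+1)$-connected. For an $n$-manifold $M$, the space
$\Bb\Diff_c(M)$ has the homology of the space of compactly supported sections of
a bundle over $M$ with fiber $\BG_n$, associated to the frame bundle.
\end{them}

In particular, $H_1(\Bb\Diff_c(M))=0$ and
$H_2(\Bb\Diff_c(\rr^n))\cong\pi_{n+2}(\BG_n)$. Put
$$A=H_2\big(\Bb\Diff_c(Y)\big).$$

By a {\em chain} in a group we mean a chain of its unnormalized bar complex, so
that
$$\del[f|g]=[g]-[fg]+[f],\qquad \del[f|g|h]=[g|h]-[fg|h]+[f|gh]-[f|g].$$
The terms of a chain are counted with multiplicity. A simplex $[g_1|\cdots|g_p]$
in $D$ is {\em small} if all products $g_i\cdots g_j$ have $C^1$-norm less than
$\frac12$. It then defines the {\em straight simplex}
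$$(t_0,\dots,t_p)\mapsto\sum_i t_i\,g_{i+1}\cdots g_p ,$$
which consists of diffeomorphisms. Modulo right translation, this is compatible
with faces. So a small $2$-cycle $z$ in $D_c$ has a class $\cl(z)\in A$. This
class vanishes if $z$ bounds a small chain, and $\cl(\tau z)=\cl(z)$.

\begin{lem}\label{lem:small}
(i) Every element of $A$ is the class of a small cycle in $D_{[1/4,3/4]}$ whose
entries lie in any prescribed neighborhood of the identity.

(ii) Let $J_1,\dots,J_m$ be disjoint, and let $z$ be a small $2$-cycle in
$D_{J_1}\times\dots\times D_{J_m}\subset D_c$ with projections $z_k$. Then
$\cl(z)=\sum_k\cl(z_k)$.
\end{lem}
\begin{pf}
(i) A cycle of $\Bb\Diff_c(Y)$ is supported in a compact set, which an isotopy
carries into $[\frac14,\frac34]\times T^{n-1}$. Barycentric subdivision commutes
with right translations. We may therefore assume that
$\sigma(t)\sigma(t')^{-1}$ is as close to the identity as we wish, for every
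simplex $\sigma$ of the cycle. The linear homotopy from $\sigma$ to the straight
simplex with the same vertices then consists of diffeomorphisms, and it is
compatible with faces and right translations.

(ii) The straight simplices lie in a product of spaces
$\Bb\Diff_c(U_k\times T^{n-1})$, where $U_k\supset J_k$ are disjoint open
intervals. Apply the K\"unneth formula and the vanishing of $H_1$.
\end{pf}

\subsection{Commutator words}

A {\em symbol} in a group is a pair $\{f,g\}$; its {\em entries} are $f$ and $g$
and its {\em value} is $[f,g]$. A {\em word} $W$ is a finite string of symbols,
and its value is the product of their values. A word with value $1$ is a
{\em relation}. If the symbols of $W$ are $\{f_k,g_k\}$, with values $c_k$, put
$$z(W)=\sum_k\Big([f_k|g_k]-[g_k|f_k]-[c_k|g_kf_k]+[c_1\cdots c_{k-1}|c_k]\Big).$$
Then $\del z(W)=[1]-[c_1\cdots c_L]$, where $L$ is the length of $W$. Thus
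$z(W)$ is a cycle if $W$ is a relation, and in that case
$z(WW')=z(W)+z(W')$. By Hopf's formula, every class in $H_2$ of a group has this
form \cite[II.5]{Brown}.

In each of the following identities, the two sides have the same value in a free
group:
\begin{align}
\{f,g\}\{g,f\}&=\emptyset,\label{m1}\\
\{ff',g\}&=\{{}^ff',{}^fg\}\{f,g\},\label{m2}\\
\{ff',g\}&=\{f,[f',g]\}\{f',g\}\{f,g\},\label{m3}\\
\{f,g\}\{p,q\}&=\{[f,g],[p,q]\}\{p,q\}\{f,g\},\label{m4}\\
\{p,q\}\{f,g\}&=\{f,g\}\{p^{[f,g]},q^{[f,g]}\},\label{m5}\\
\{[f,g],{}^gh\}\{[g,h],{}^hf\}\{[h,f],{}^fg\}&=\emptyset,\label{m6}\\
\{f^2,q\}&=\{f,{}^fq\cdot q\}\{{}^fq,[q,f]\}.\label{m7}
\end{align}
Here \eqref{m6} is the Hall--Witt identity. We also allow the inverse
identities, obtained by reversing both words and exchanging the entries of every
symbol. A {\em move} replaces a subword which is an instance of one side of one
of these identities by the corresponding instance of the other side.

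\begin{lem}\label{lem:move}
If $W'$ is obtained from $W$ by a move, then $z(W)-z(W')$ bounds a $3$-chain
with at most $C$ terms. Its entries are products of at most $C$ factors. Each
factor is one of the elements substituted in the identity, the inverse of one,
or the value of the part of $W$ preceding the subword.
\end{lem}
\begin{pf}
For each of the finitely many identities $U=V$, the chain $z(U)-z(V)$ is a
$2$-cycle of a free group, and so bounds a fixed chain. Let $w$ be the value of
the preceding part. Let $u_1,u_2,\dots$ be the values of the symbols of $U$, and
$u$ their product. The contribution of $U$ to $z(W)$ differs from
$z(U)+[w|u]-[w|1]$ by the boundary of $\sum_k[w|u_1\cdots u_{k-1}|u_k]$. The
same holds for $V$, with the same $u$. All other terms of $z(W)$ and $z(W')$
agree.
\end{pf}

We shall use two standard facts. A perfect group $G$ has a universal central
extension, which is functorial in $G$ and has kernel $H_2(G)$
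\cite[\S5]{Milnor}. And if $G$ is perfect and $p,q:G\to G'$ are homomorphisms
with commuting images, then by the K\"unneth formula
\begin{equation}\label{eq:add}
(pq)_*=p_*+q_*\quad\text{on }H_2(G).
\end{equation}

\section{Families of Diffeomorphisms}

We will apply a single formula to infinitely many diffeomorphisms at once, and
we need the outputs to be small when the inputs are. It is convenient to treat
such formulas as the elements of a group. We show here that these groups are
perfect, and deduce a way of turning cycles on the torus into cycles on the
cylinder.

\subsection{H\"older families}

\begin{defn}
A {\bf parameter space} is a set $X$ with a nondecreasing sequence of functions
$x\mapsto\|x\|_r\in[0,\infty)$, $r\geq0$. A {\bf neighborhood} in $X$ is a set
containing some $\{\|x\|_r\leq\theta\}$ with $\theta>0$. A map $a$ from a
neighborhood in $X$ to another parameter space is {\bf H\"older} if for every
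$r$ there are $r'$ and $\theta>0$ such that
$$\|a(x)\|_r\leq\|x\|_{r'}^\theta\quad\text{whenever}\quad\|x\|_{r'}\leq\theta .$$
We identify maps which agree on a neighborhood.
\end{defn}

Subgroups of $D$ and their finite products are parameter spaces. H\"older maps
can be composed. By Lemma~\ref{lem:est}, H\"older maps into $D$ form a group
under pointwise operations. A smooth map between Fr\'echet spaces which
preserves the origin is H\"older, since its derivative is continuous.

For a parameter space $X$, we consider the following groups of H\"older maps.
\begin{itemize}
\item $\TT(X)$ consists of the maps to $D_T$.
\item For an open interval $J$, $\NN_J(X)$ consists of the maps with values in
$D_{J'}$ for some compact $J'\subset J$. We write $\NN(X)=\NN_\rr(X)$.
\item $\PP(X)$ consists of the maps to $D$ whose values, for some fixed $\ell$,
are the identity on $\{x_1\geq\ell\}$ and agree with an element of $D_T$ on
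$\{x_1\leq-\ell\}$.
\end{itemize}
These groups are contravariant in $X$, which we often omit. Taking the periodic
part gives an exact sequence
$$1\to\NN\to\PP\to\TT\to1 ;$$
for surjectivity, multiply $f-\id$ by a cutoff function of $x_1$. The
automorphism $\tau$ acts on this sequence, trivially on $\TT$. For $p\in\PP$ put
$d(p)=p^{-1}\tau(p)\in\NN$. Then
\begin{equation}\label{eq:d}
d(pq)=d(p)^q\,d(q).
\end{equation}
If $g\in\NN_J$ with $J$ of length $1$, then $p_g=\prod_{k<0}\tau^k(g)$ lies in
$\PP$ and satisfies $d(p_g)=g$.

On any finite subset of $\NN$, conjugation by $p\in\PP$ agrees with conjugation
by an element of $\NN$, obtained by cutting off $p$ far to the left. Hence
$\PP$ acts trivially on the homology of $\NN$.

\subsection{Perfectness}

\begin{lem}\label{lem:flow}
Let $V$ be a $\zz^n$-periodic vector field. Then conjugation by $\exp V$ acts
trivially on $H_1(\TT)$. The same holds for $H_1(\NN)$ if $V$ is a compactly
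supported vector field on $Y$.
\end{lem}
\begin{pf}
Let $h$ be an element of the group, and $\phi=\exp V$. At each value of the
parameter put
$$m=\big\lceil\|h\|_0^{-1/4}\big\rceil,\qquad\psi=\exp(V/m),\qquad
H=h\cdot{}^{\psi}h\cdots{}^{\psi^{m-1}}h ,$$
and put $\psi=H=\id$ where $h=\id$. The flow of $V$ for times in $[0,1]$ is
bounded in every norm. So near the identity, by Lemma~\ref{lem:est},
$$\|\psi\|_r\leq C'\|h\|_0^{1/4},\qquad
\|H\|_r\leq C'm\|h\|_r\leq C''\|h\|_0^{1/4}\|h\|_{2r}^{1/2},$$
with constants depending on $r$ and $V$. Thus $\psi$ and $H$ belong to the
group. Since ${}^\psi H=h^{-1}H\cdot{}^\phi h$, the elements $h$ and ${}^\phi h$
have the same class in $H_1$.
\end{pf}

\begin{prop}\label{prop:perfect}
The groups $\TT(X)$ and $\NN_J(X)$ are perfect.
\end{prop}
\begin{pf}
Let $R_\lambda$ be the translation by $\lambda\in\rr^n$. We use Herman's theorem
\cite{Herman}, see also \cite{HRT}: there are $\alpha\in\rr^n$ and smooth maps
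$f\mapsto\lambda(f)\in\rr^n$ and $f\mapsto h(f)\in D_T$, defined near the
identity of $D_T$ and sending it to $0$ and $\id$, such that
$f=R_{\lambda(f)}[h(f),R_\alpha]$.

The translations lie in the connected Lie subgroup $G\subset D_T$ which covers
$PSL_2(\rr)^n$, acting on the $n$ circles. Choose $a_1,a_2\in G$ on
one-parameter subgroups, such that the images of $1-\mathrm{Ad}_{a_1}$ and
$1-\mathrm{Ad}_{a_2}$ span the Lie algebra. Then
$(k_1,k_2)\mapsto[k_1,a_1][k_2,a_2]$ is a submersion at $(1,1)$, and has a smooth
local section. So every element of $\TT$ is a product of three commutators
$[h,\exp V]$ with $h\in\TT$ and $V$ fixed. By Lemma~\ref{lem:flow}, $\TT$ is
perfect.

On a given element of $\NN$, $\tau$ acts as conjugation by the flow of a
compactly supported vector field. So $\tau$ acts trivially on $H_1(\NN)$. By
\eqref{eq:d}, $d$ induces a homomorphism $\PP\to H_1(\NN)$ which vanishes on
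$\NN$. It factors through $\TT$, and is therefore zero. Hence $g=d(p_g)$ is
trivial in $H_1(\NN)$ whenever $g\in\NN_J$ with $J$ of length $1$.

Such elements generate $\NN$. Indeed, given $g$, put $g_k=\id+\chi_k(g-\id)$,
where the $\chi_k(x_1)$ are the partial sums of a fine partition of unity. Then
$g$ is the product of the elements $g_{k-1}^{-1}g_k$, and these are supported in
narrow strips. So $\NN$ is perfect. Finally, a diffeomorphism $J\cong\rr$
identifies $\NN_J$ with $\NN$.
\end{pf}

\subsection{From the torus to the cylinder}

Let $H(X)=H_2(\NN(X))/(\tau-1)H_2(\NN(X))$. If $Z$ is a chain in $\NN(D_T^2)$
and $f,g\in\TT(X)$, we write $Z(f,g)$ for its pullback to $\NN(X)$.

\begin{prop}\label{prop:Z}
There is a $2$-cycle $Z$ in $\NN(D_T^2)$ with the following properties, for
every $X$.

(i) For $f,g,h\in\TT(X)$, we have $Z(g,h)-Z(fg,h)+Z(f,gh)-Z(f,g)=0$ in $H(X)$.

(ii) If $y=\sum\pm[f|g]$ is a $2$-cycle in $\NN_{(0,1)}(X)$, then
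$\sum\pm Z(f^\per,g^\per)=y$ in $H(X)$.
\end{prop}
\begin{pf}
Let $E$ be the quotient of the universal central extension of $\NN$ by
$(\tau-1)H_2(\NN)$. It is a central extension of $\NN$ by $H$. Both $\PP$ and
$\tau$ act on $E$, trivially on $H$. Let $\hat\PP$ be the set of pairs $(p,e)$
with $p\in\PP$ and $e\in E$ a lift of $d(p)$. By \eqref{eq:d}, the formula
$$(p,e)(q,e')=(pq,\,e^q e')$$
makes $\hat\PP$ a central extension of $\PP$ by $H$.

For $g\in\NN$ put $\iota(g)=(g,\hat g^{-1}\tau(\hat g))$, where $\hat g\in E$ is
any lift. This is a well-defined homomorphism. Its image is normal. Indeed, for
$(q,e)\in\hat\PP$ we have $\tau(q)=q\,d(q)$, so
$\tau(\hat g^q)=e^{-1}\tau(\hat g)^qe$. Consequently
$$(q,e)\,\iota(g^q)=\big(gq,\ (\hat g^q)^{-1}e\,\tau(\hat g^q)\big)
=\big(gq,\ (\hat g^{-1}\tau(\hat g))^q e\big)=\iota(g)\,(q,e).$$
Thus $\hat\TT=\hat\PP/\iota(\NN)$ is a central extension of $\TT$ by $H$, which
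is natural in $X$.

Choose a lift $\xi\in\hat\TT(D_T)$ of the identity map of $D_T$. Then
$f\mapsto f^*\xi$ is a section of $\hat\TT(X)\to\TT(X)$ for every $X$. Let $Z$
be a cycle representing the value of its cocycle on the two projections
$D_T^2\to D_T$. By naturality, the value of the cocycle on any pair $(f,g)$ is
$Z(f,g)$. This proves (i).

Let $E'$ be the preimage of $\NN_{(0,1)}$ in $E$. For $h\in\NN_{(0,1)}$, the
element $p_h$ commutes with $\NN_{(0,1)}$. As this group is perfect, $p_h$ acts
trivially on $E'$. Therefore $\hat g\mapsto(p_g,\hat g)$ defines a homomorphism
$E'\to\hat\TT$ which covers $g\mapsto g^\per$ and is the identity on $H$. So the
cocycles of $E'$ and $\hat\TT$ take the same value on $y$. The cocycle of the
universal central extension evaluates on a cycle to its homology class, and (ii)
follows.
\end{pf}

For a pair $(f,g)\in D_T^2$ close to the identity, the value of $Z$ at $(f,g)$
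is a small cycle in $D_c$. We put
\begin{equation}\label{eq:c}
c[f|g]=\cl\big(Z(f,g)\big)\in A,
\end{equation}
and extend $c$ linearly to chains. By (i), applied to $X=D_T^3$, there is a
neighborhood $U$ of the identity in $D_T$ such that
\begin{equation}\label{eq:cocycle}
c(\del y)=0\quad\text{for every $3$-chain $y$ with entries in }U .
\end{equation}

\section{Infinite Sums of Cycles}\label{sec:sum}

Our aim in this section is to extend \eqref{eq:cocycle} to infinite series of
$3$-chains which converge fast enough.

Fix $0<\eps_0<1$ and define $\eps_{j+1}=\eps_j^{6/5}$. A sequence of numbers
$N_j$ is {\em slow} if for every $\theta>0$ we have $N_j\leq\eps_j^{-\theta}$
for large $j$. Shifts, partial sums and products of slow sequences are slow.

\begin{defn}
A sequence $(y_j)$ of chains in $D_T$ is {\bf negligible} if the number of terms
of $y_j$ is slow, and if for every $r$ there is $\theta>0$ such that, for large
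$j$, all entries $g$ of $y_j$ satisfy $\|g\|_r\leq\eps_j^\theta$.
\end{defn}

A {\em graded set} is a set $I=\coprod_jI_j$ such that $|I_j|$ is slow. We make
it a parameter space by putting $\|i\|_r=\eps_j$ for $i\in I_j$ and all $r$. The
positive terms of a negligible sequence of $p$-chains form a H\"older map from a
graded set to $D_T^p$, and so do the negative terms.

\subsection{Compactification}

Let $\mathcal S\subset D$ be the group of all $\id+u$ such that $u$ vanishes for
$x_1\ll0$ and decays as $x_1\to+\infty$, with all its derivatives, faster than
any power of $x_1$. A {\em shift} is a diffeomorphism
$(x_1,x')\mapsto(x_1+\vartheta(x_1),x')$, where $\vartheta$ is nondecreasing,
vanishes for $x_1\ll0$, and satisfies
$\vartheta^{(k)}(x_1)=O(x_1^{1/2-k})$ as $x_1\to+\infty$ for all $k\geq0$.

Choose a diffeomorphism $\rho:\rr\to(-\infty,0)$ with $\rho(x_1)=x_1$ for
$x_1\ll0$ and $\rho(x_1)=-1/\log x_1$ for $x_1\gg0$. We use the same letter for
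the embedding $\rho\times\id:Y\to Y$.

\begin{lem}\label{lem:flat}
If $F$ is a shift or an element of $\mathcal S$, then $\rho F\rho^{-1}$, extended
by the identity, belongs to $\Diff_c(Y)$. If $F$ is a shift, it lies in the
identity component.
\end{lem}
\begin{pf}
In the coordinates $(y,x')$ with $y=\log x_1$, the map $F-\id$ and all its
derivatives are $O(e^{-y/2})$. Passing to the coordinate $-1/y$ only introduces
factors polynomial in $y$. So $\rho F\rho^{-1}-\id$ is flat along $x_1=0$. A
shift is joined to the identity by replacing $\vartheta$ with $t\vartheta$.
\end{pf}

The same estimate holds in smooth families. Hence a small $2$-cycle $z$ in
$\mathcal S$ has a class $\cl(z)\in A$, obtained by conjugating its straight
simplices by $\rho$. Since $\rho$ is isotopic to the identity as an embedding,
this extends the earlier definition.

Let $\GG$ be the group of sequences $(F_j)$ in $\mathcal S$ with
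$\|F_j\|_1\to0$, and let $\bar A$ be the group of all sequences in $A$. In both
cases we identify sequences which agree for large $j$. Every chain in $\GG$ is
small for large $j$. So we obtain a homomorphism $\cl:H_2(\GG)\to\bar A$.

\subsection{Rearrangement}

Fix an interval $J=(-\ell,\ell)$. For an integer $k\geq1$, the {\em slot} $k$ is
the strip where $x_1\in J+2\ell k$. If $g$ is supported in the strip $x_1\in J$,
we write $g^{(k)}$ for its translate to the slot $k$.

Let $I$ be a graded set. A {\em placement} $E$ assigns to the elements $i\in I$
pairwise disjoint finite sets $E_i$ of slots, in such a way that the largest
slot assigned to $I_j$ is slow. It defines a homomorphism
$$\Pi_E:\NN_J(I)\to\GG,\qquad
(g_i)_{i\in I}\mapsto\Big(\prod_{j'\geq j}\ \prod_{i\in I_{j'}}\ \prod_{k\in E_i}g_i^{(k)}\Big)_j\ .$$
The infinite products lie in $\mathcal S$. Indeed, for $i\in I_{j'}$ each norm
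of $g_i$ is eventually bounded by a positive power of $\eps_{j'}$, whereas the
positions of its slots are slow. Put
$$S_E=\cl\circ(\Pi_E)_*:H_2(\NN_J(I))\to\bar A .$$
We have two rules.
\begin{itemize}
\item[(a)] If $E$ and $E'$ use disjoint sets of slots, then
$S_{E\sqcup E'}=S_E+S_{E'}$. This follows from \eqref{eq:add} and
Proposition~\ref{prop:perfect}.
\item[(b)] If a shift $\phi$ carries each slot used by $E$ onto a slot by a
translation, then $S_{\phi E}=S_E$. Indeed, conjugation by $\phi$ carries the
straight simplices for $E$ to those for $\phi E$, and $\rho\phi\rho^{-1}$ acts
trivially on $A$ by Lemma~\ref{lem:flat}.
\end{itemize}

We now arrange the slots in a two-dimensional array. Call
$\{4^k,\dots,4^{k+1}-1\}$ the $k$-th {\em block}, and cut it into $3\cdot2^k$
{\em rows} of $2^k$ consecutive slots. Number all the rows $m=0,1,2,\dots$ from
left to right. Let $(m,l)$ be the slot in position $l\geq0$ of row $m$. Row $m$
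has more than $m/6$ slots, and their positions are $O(m^2)$.

The step $(m,l)\mapsto(m,l+1)$ is realized by a shift $\phi$, with
$\vartheta=2\ell$ on $x_1\geq0$. The step $(m,l)\mapsto(m+1,l)$ moves each slot
of the $k$-th block by $2^k$ slots. On the even blocks it is realized by a shift
$\phi_0$: take $\vartheta=2\ell\cdot2^k$ on the $k$-th block for $k$ even, and
interpolate across the odd blocks by rescaled copies of one function. On the odd
blocks it is realized by a similar shift $\phi_1$.

An {\em enumeration} of $I$ is an injective map $q:I\to\{1,2,\dots\}$ such that
$\max_{I_j}q$ is slow. For example, we may list $I$ in order of degree. We write
$S_q=S_E$ for the placement $E_i=\{(6q(i),0)\}$.

\begin{prop}\label{prop:rearrange}
The homomorphism $S_q$ does not depend on the enumeration $q$.
\end{prop}
\begin{pf}
Given two enumerations $q$ and $q'$, the function $(q+q')^2+q$ is an enumeration
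which dominates both. So it suffices to compare $q$ and $q'$ when $q\leq q'$.
Consider, for each $i$, the route
$$(6q(i),0)\longrightarrow(6q(i),q(i))\longrightarrow(6q'(i),q(i))
\longleftarrow(6q'(i),0).$$
Each arrow is a run of consecutive steps along a row or a column. These slots
exist, since every row $m\geq6q(i)$ has more than $q(i)$ slots.

Fix one of the three arrows. The runs belonging to different $i$ are disjoint,
because they lie in different rows or in different columns. Let $E^-$ and $E^+$
be the placements given by the first and the last slots of the runs. Let $E$
consist of all the slots of the runs except the last ones, and $E'$ of all
except the first ones. For runs along rows, $E'=\phi E$. For runs along columns,
split $E=E^0\sqcup E^1$ according to the parity of the block; then
$E'=\phi_0E^0\sqcup\phi_1E^1$. In both cases $S_E=S_{E'}$ by (a) and (b). Since
$E\sqcup E^+=E^-\sqcup E'$, rule (a) gives $S_{E^+}=S_{E^-}$.
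\end{pf}

We denote the common value by $S_I$. It is invariant under bijections of graded
sets, and by (a) it is additive under disjoint unions. If $\alpha$ is a cycle
such that $\alpha$ and $\tau\alpha$ both lie in $\NN_J(I)$, then
\begin{equation}\label{eq:tau}
S_I(\tau\alpha)=S_I(\alpha),
\end{equation}
as we see by conjugating with a shift having $\vartheta=1$ on $x_1\geq0$.
Finally, separate the factors of degree $j$ in $\Pi_E$ from those of degree at
least $j+1$. Then \eqref{eq:add} and Lemma~\ref{lem:small}(ii) give
\begin{equation}\label{eq:tail}
S_I(\alpha)_j-S_I(\alpha)_{j+1}=\sum_{i\in I_j}\cl\big(\alpha(i)\big)
\quad\text{for large }j .
\end{equation}

\subsection{Summation}

\begin{them}\label{thm:sum}
Let $(z_j)$ and $(y_j)$ be negligible sequences of $2$-chains and $3$-chains in
$D_T$ such that $z_j-z_{j+1}=\del y_j$. Then $c(z_j)=0$ for all large $j$.
\end{them}
\begin{pf}
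For $X=D_T^3$, Proposition~\ref{prop:Z}(i) says that
\begin{equation}\label{eq:univ}
Z(g,h)-Z(fg,h)+Z(f,gh)-Z(f,g)=\tau Z'-Z'+\del Z'',
\end{equation}
for some $2$-cycle $Z'$ and $3$-chain $Z''$ in $\NN(D_T^3)$. Choose $J$ so large
that all the chains in \eqref{eq:univ} lie in $\NN_J$.

For a graded set $I$ and a H\"older map $\sigma:I\to D_T^2$, put
$S(\sigma)=S_I(\sigma^*Z)$. A negligible sequence $w=(w_j)$ of $2$-chains is a
difference of two such families $\sigma^+$ and $\sigma^-$. Put
$$S(w)=S(\sigma^+)-S(\sigma^-)\in\bar A.$$
If $w$ is also the difference of $\sigma_1^+$ and $\sigma_1^-$, then the families
$\sigma^+\sqcup\sigma_1^-$ and $\sigma_1^+\sqcup\sigma^-$ differ by a bijection
of graded sets. So $S(w)$ is well-defined and additive in $w$, by
Proposition~\ref{prop:rearrange}.

Pull back \eqref{eq:univ} along the families of positive and negative terms of
$(y_j)$, and use \eqref{eq:tau}. This gives $S\big((\del y_j)_j\big)=0$. Writing
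$z=(z_j)_j$, we conclude that $S(z)=S\big((z_{j+1})_j\big)$. We may compute the
right hand side with the same enumerations as the left hand side, and its $j$-th
term is then $S(z)_{j+1}$. Thus $S(z)_j=S(z)_{j+1}$ for large $j$. By
\eqref{eq:tail} and \eqref{eq:c}, the difference of these two elements is
$c(z_j)$.
\end{pf}

\section{Relations near the Identity}\label{sec:newton}

In this section we produce series to which Theorem~\ref{thm:sum} applies. For
$n=1$ there is an obstruction. It is given by the Bott--Thurston cocycle
\cite{Bott}
$$\gv[f|g]=\int\log(f'\circ g)\,(\log g')'\,dx ,$$
where the integral is over a period for $D_T$, and over $\rr$ for $D_c$. Put
$\omega(u,v)=\int_0^1u'v''dx$. For $f=\id+u$ and $g=\id+v$ in $D_T$, with
$\|u\|_2,\|v\|_2\leq\frac12$, we have
\begin{equation}\label{eq:gv}
\big|\gv[f|g]-\omega(u,v)\big|\leq C\|u\|_2\|v\|_2(\|u\|_2+\|v\|_2).
\end{equation}
For $n\geq2$ we put $\gv=0$ and $\omega=0$. We write $\gv(W)$ for $\gv(z(W))$.

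\subsection{Lie algebra central extensions}

Let $\ww$ be the Lie algebra of vector fields on $T^n$ whose coefficients are
trigonometric polynomials. Let $\ww_K$ be the subspace with frequencies of
length at most $K$. For a tensor $\lambda$ over $\ww$, let $|\lambda|$ be the sum
of the absolute values of its Fourier coefficients. The boundary operator is
given by $\del(u\wedge v)=[u,v]$ and
$$\del(u\wedge v\wedge w)=[u,v]\wedge w+[v,w]\wedge u+[w,u]\wedge v .$$
It is known that $H_2(\ww)=0$ for $n\geq2$, and that $\omega:H_2(\ww)\to\rr$ is
an isomorphism for $n=1$ \cite{RSS,DZ}. We need this with polynomial bounds.

\begin{lem}\label{lem:lie}
There is a constant $C_0\geq1$ such that for $K\geq2$ and
$\lambda\in\wedge^2\ww_K$ there exists $\beta\in\wedge^3\ww_{C_0K}$ with
$$|\beta|\leq K^{C_0}|\lambda|,\qquad
|\lambda-\del\beta|\leq K^{C_0}\big(|\del\lambda|+|\omega(\lambda)|\big).$$
\end{lem}
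\begin{pf}
We may work over $\cc$ and take real parts at the end. Write
$\lambda=\sum_k\lambda_k$ according to the total frequency $k\in\zz^n$. If
$k_a\neq0$ and $e_a$ is the $a$-th constant field, then
$$\del(\lambda_k\wedge e_a)=\del\lambda_k\wedge e_a-2\pi ik_a\lambda_k .$$
This disposes of all $k\neq0$. Since $\omega(\lambda_k)=0$ for these $k$, we may
assume that $\lambda=\lambda_0$.

For $u\in\cc^n$ and $m\in\zz^n$ put $u_m=e^{2\pi im\cdot x}u$. Then
$$[u_m,v_l]=2\pi i\big((m\cdot v)u-(l\cdot u)v\big)_{m+l}.$$
Let $k\neq0$, let $m$ be a lattice point nearest to $k/3$, and put $l=k-m$ and
$u=k/|k|$. The linear map $v\mapsto(m\cdot v)u-(l\cdot u)v$ differs by an
operator of bounded norm from $v\mapsto\frac{|k|}3\big((u\cdot v)u-2v\big)$.
So there is $K_0$ such that for $|k|>K_0$ its inverse has norm at most $C/|k|$,
and $|m|,|l|\leq\frac34|k|$. For such $k$, every $v'_k$ has the form $[u_m,v_l]$
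with $|v|\leq C|v'|/|k|$. Hence
$$v'_k\wedge w_{-k}=\del(u_m\wedge v_l\wedge w_{-k})
-[v_l,w_{-k}]\wedge u_m-[w_{-k},u_m]\wedge v_l .$$
The last two terms have frequencies $\pm m$ and $\pm l$, and norms at most
$C|v'||w|$. After $O(\log K)$ rounds of this substitution we obtain
$\lambda=\del\beta_1+\lambda'$, where $\beta_1\in\wedge^3\ww_K$,
$\lambda'\in\wedge^2\ww_{K_0}$ and $|\beta_1|,|\lambda'|\leq K^C|\lambda|$.

We have $\del\lambda'=\del\lambda$ and $\omega(\lambda')=\omega(\lambda)$. On the
fixed finite dimensional space $\wedge^2\ww_{K_0}$, the common kernel of $\del$
and $\omega$ consists of boundaries. So there is $\beta_2$, in a fixed finite
dimensional space, with $|\beta_2|\leq C|\lambda'|$ and
$|\lambda'-\del\beta_2|\leq C(|\del\lambda|+|\omega(\lambda)|)$. Take
$\beta=\beta_1+\beta_2$.
\end{pf}

\subsection{Improving a relation}

Let $W$ be a word in $D_T$ and $0<\eps<1$. We write $L$ for the length of $W$,
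and $B_r$ for the maximum of $1$ and the $C^r$-norms of its entries. Let $K$ be
the least integer $\geq2$ such that each entry of $W$ is within $C^0$-distance
$\eps^2$ of some $\id+u$ with $u\in\ww_K$. By Jackson's approximation theorem,
\begin{equation}\label{eq:jackson}
K^r\leq C_r\,\eps^{-2}B_r\quad\text{for all }r .
\end{equation}
Put $\Lambda=K\log(1/\eps)$.

\begin{prop}\label{prop:step}
There are constants $\gamma>0$ and $C_1$, depending only on $n$, with the
following property. Let $r_0\geq1/\gamma$, and let $\eps$ be small enough in
terms of $r_0$. Let $W$ be a relation in $D_T$ with $\gv(W)=0$, whose entries
have $C^0$-norm at most $\eps$. Assume that
$$L\leq\eps^{-\gamma},\qquad K\leq\eps^{-\gamma},\qquad B_{r_0}\leq\eps^{-20}.$$
Then there are a relation $W'$ and a $3$-chain $y$ with $z(W)-z(W')=\del y$, such
that

(i) $W'$ has length at most $L\Lambda^{C_1}$, and $y$ has at most
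$(L\Lambda)^{C_1}$ terms;

(ii) the entries of $W'$ have $C^0$-norm at most $\eps^{6/5}$, and those of $y$
have $C^0$-norm at most $\eps^{1/2}$;

(iii) every entry $g$ of $W'$ or $y$ satisfies
\begin{equation}\label{eq:high}
\|g\|_r\leq C_r\,\eps^{-3}B_r\quad\text{for all }r .
\end{equation}
\end{prop}
\begin{pf}
We write $s\lesssim t$ if $s\leq C'\eps^{-C\gamma}t$, where $C$ depends only on
$n$, and $C'$ only on $n$ and $r_0$. Only finitely many pairs of such constants
occur. We may therefore choose $\gamma$, and then the bound on $\eps$, so that
every factor $C'\eps^{-C\gamma}$ is at most $\eps^{-1/100}$. Note that
$L\Lambda\lesssim1$.

{\em Step 1: orders.}
We say that a diffeomorphism or a vector field has {\em order} $a$, where
$0\leq a\leq4$, if its $C^0$-norm is $\lesssim\eps^a$. If it also satisfies
\eqref{eq:high}, then its $C^2$-norm is $\lesssim\eps^a$ too. This follows by
interpolation with the $C^{r_0}$-norm, since $1/r_0\leq\gamma$.

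Put $V=\ww_{2C_0K}$. Call a diffeomorphism {\em basic} if it is an entry of $W$,
or if it is $\id+u$ with $u\in V$ of order $\frac23$. By Bernstein's inequality
and \eqref{eq:jackson}, a basic element has $C^r$-norm at most
$C_r\eps^{-2}B_r$. By Lemma~\ref{lem:est}(ii), a product of $\lesssim1$ basic
elements and their inverses has $C^r$-norm at most $C_r\eps^{-2.01}B_r$. All the
diffeomorphisms in Steps 2--4 are such products. So by Lemma~\ref{lem:est}(iv),
orders add under commutators. They are also preserved by conjugation.

{\em Step 2: calculus modulo errors.}
Consider symbols whose entries have orders $a,b\geq\frac23$. Such a symbol is a
{\em term} if $a+b=2$, and an {\em error} if $a+b=\frac83$. An {\em operation}
on a word is a move, or the insertion or deletion of an error. We write
$U_1\approx U_2$ if the words $U_1$ and $U_2$ are connected by operations.

Let $a,b\geq\frac23$ and $a+b=2$. For $u,v\in V$ write
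$\la u,v\ra=\{\id+u,\id+v\}$. Each of the following rules takes a bounded number
of operations. The rules (B)--(D) hold equally with the two entries exchanged.
\begin{itemize}
\item[(A)] Terms commute. Indeed, the extra symbol in \eqref{m4} has orders
$(2,2)$.
\item[(B)] If $f,f'$ have order $a$ and $g$ has order $b$, then
$\{ff',g\}\approx\{f,g\}\{f',g\}$. Indeed, the extra symbol in \eqref{m3} has
orders $(a,2)$.
\item[(C)] If $f,\tilde f$ have order $a$, their difference has order
$a+\frac23$, and $g$ has order $b$, then $\{\tilde f,g\}\approx\{f,g\}$. Apply
(B) to $f'=f^{-1}\tilde f$, for which $\{f',g\}$ is an error.
\item[(D)] If $u,u'$ have order $a$ and $v$ has order $b$, then
$\la u+u',v\ra\approx\la u,v\ra\la u',v\ra$. This follows from (B) and (C), since
$(\id+u)(\id+u')$ and $\id+u+u'$ differ by order $2a\geq a+\frac23$.
\item[(E)] If $u,v,w\in\ww_{C_0K}$ have order $\frac23$, then
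$$\la[u,v],w\ra\,\la[v,w],u\ra\,\la[w,u],v\ra\approx\emptyset .$$
Apply \eqref{m6} to $f=\id+u$, $g=\id+v$ and $h=\id+w$. The element $[f,g]$
differs from $\id+[u,v]$ by order $2$, and ${}^gh$ differs from $h$ by order
$\frac43$. So (C) applies, with $(a,b)=(\frac43,\frac23)$, to both entries of
each symbol.
\end{itemize}
Since $\la0,v\ra$ and $\la u,0\ra$ are errors, (D) implies
\begin{equation}\label{eq:double}
\la-u,v\ra\approx\la u,-v\ra,\qquad\la2u,v\ra\approx\la u,2v\ra .
\end{equation}

{\em Step 3: a normal form.}
Let $(e_\mu)$ be the real Fourier basis of $V$, and put $\delta=\eps^{2/3}$. For
a tensor $\lambda=\sum\lambda_{\mu\nu}\,e_\mu\otimes e_\nu$ with
$|\lambda|\lesssim\eps^2$, put
$$N(\lambda)=\prod_{\mu,\nu}\big\la\delta e_\mu,\ \delta^{-1}\lambda_{\mu\nu}e_\nu\big\ra,$$
in some fixed order. We claim that if $\la u,v\ra$ is a term, then
\begin{equation}\label{eq:normal}
N(\lambda)\,\la u,v\ra\approx N(\lambda+u\otimes v)
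\end{equation}
in at most $\Lambda^C$ operations. By (A) and (D), it is enough to show that
$$\la se_\mu,te_\nu\ra\approx\la\delta e_\mu,\delta^{-1}st\,e_\nu\ra
\quad\text{when }|s|,|t|\lesssim\delta\text{ and }|st|\lesssim\eps^2 .$$
Expand $s/\delta$ in binary, and write $s=s'\pm\sum_k2^k\delta$. Here
$|s'|\leq\eps^2$, and the sum has $O(\log\frac1\eps)$ summands, with
$\eps^2/2\leq2^k\delta\leq|s|$. The symbols $\la s'e_\mu,te_\nu\ra$ and
$\la\delta e_\mu,\delta^{-1}s't\,e_\nu\ra$ are errors. Applying
\eqref{eq:double} $O(\log\frac1\eps)$ times turns
$\la\pm2^k\delta e_\mu,te_\nu\ra$ into $\la\delta e_\mu,\pm2^kt\,e_\nu\ra$. All
the intermediate symbols are terms, because both coefficients stay
$\lesssim\delta$ and their product stays at most $|st|$ in absolute value.
Adding up by (D) proves the claim.

{\em Step 4: $W\approx\emptyset$.}
Let $\{f_i,g_i\}$ be the symbols of $W$. Choose $u_i,v_i\in\ww_K$ within $\eps^2$
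of $f_i-\id$ and $g_i-\id$. By (C), $W\approx\prod_i\la u_i,v_i\ra$. Put
$\lambda=\sum_iu_i\wedge v_i$, so that $|\lambda|\lesssim\eps^2$.

Since $W$ is a relation, Lemma~\ref{lem:est}(iv) gives
$|\del\lambda|\lesssim\eps^3$. By \eqref{eq:gv} and the formula for $z(W)$, the
number $\gv(W)$ differs from $2\omega(\lambda)$ by $\lesssim\eps^3$. So
$|\omega(\lambda)|\lesssim\eps^3$. Lemma~\ref{lem:lie} now provides
$\beta\in\wedge^3\ww_{C_0K}$ with
$$|\beta|\lesssim\eps^2,\qquad|\lambda-\del\beta|\lesssim\eps^3 .$$

Write $-\beta$ as a sum of at most $\Lambda^C$ products $u\wedge v\wedge w$ of
fields of order $\frac23$, and append the corresponding words (E). We obtain a
product of terms $\la u,v\ra$ whose tensor $\sum u\otimes v$ has image
$\lambda-\del\beta$ in $\wedge^2V$. We cancel its symmetric part by appending at
most $\Lambda^C$ words $\la u,v\ra\la v,u\ra$, with $u,v$ of order $1$, using
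\eqref{m1}. Then we apply \eqref{eq:normal} to one term at a time, starting from
$N(0)\approx\emptyset$. This gives $W\approx N(\lambda')$ with
$|\lambda'|\lesssim\eps^3$. Every symbol of $N(\lambda')$ is an error. Hence
$W\approx\emptyset$, in at most $L\Lambda^C$ operations. The entries of all the
symbols used so far are products of boundedly many basic elements and their
inverses.

We turn this into a sequence of moves. Instead of deleting an error, we carry it
to the right end of the current word by \eqref{m5}, and store it in front of the
errors stored before. Instead of inserting an error $\{p,q\}$, we insert
$\{p,q\}\{q,p\}$ and store $\{q,p\}$. Storing conjugates the entries by a product
of $\lesssim1$ values, so the stored symbols are still errors. Thus at most
$(L\Lambda)^C$ moves transform $W$ into a product of at most $L\Lambda^C$ errors.

{\em Step 5: balancing the errors.}
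Let $\{p,q\}$ be one of these errors, with orders $a+b=\frac83$. By symmetry we
may assume that $\frac23\leq a\leq b$. If $a\geq\frac54$ we leave it alone.
Otherwise put $P=p-\id$, $\psi_k=\exp(2^{-k}P)$, and write $p=\psi_0p'$. By
Lemma~\ref{lem:est}(iii), $p'$ has order $2a\geq\frac43$. The move \eqref{m2}
replaces $\{p,q\}$ by
$$\{{}^{\psi_0}p',{}^{\psi_0}q\}\,\{\psi_0,q\},$$
and both entries of the first symbol have order $\frac43$.

Define $q_0=q$ and $q_{k+1}={}^{\psi_{k+1}}q_k\cdot q_k$. The move \eqref{m7}
replaces $\{\psi_k,q_k\}$ by
$$\{\psi_{k+1},q_{k+1}\}\,\{{}^{\psi_{k+1}}q_k,[q_k,\psi_{k+1}]\}.$$
We stop at the first $m$ with $2^m\geq\eps^{a-5/4}$. Then
$m=O(\log\frac1\eps)$, $2^m\leq2\eps^{-7/12}$, and $\psi_m$ has order $\frac54$.

For $k\leq m$, the element $q_k$ is a product of $2^k$ conjugates of $q$ by
diffeomorphisms $\exp(tP)$ with $0\leq t\leq1$. Each conjugate has order $b$ and
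$C^r$-norm at most $C_r\eps^{-2.01}B_r$. The sum of their $C^1$-norms is
$\lesssim2^m\eps^b\lesssim\eps^{17/12}$. By Lemma~\ref{lem:est}(ii), $q_k$ has
order $\frac{17}{12}$ and $C^r$-norm at most $C_r\eps^{-2.6}B_r$.

So $O(\log\frac1\eps)$ moves replace each error by $O(\log\frac1\eps)$ symbols
whose entries all have order $\frac54$, and hence $C^0$-norm at most
$\eps^{6/5}$. Let $W'$ be the resulting word, and let $y$ be the sum of the
chains given by Lemma~\ref{lem:move} for all the moves. The bounds in (i) have
been established. Each entry of $y$ is a product of $\lesssim1$ elements of order
$\frac23$ and of $C^r$-norm at most $C_r\eps^{-2.6}B_r$. This gives (ii) and
(iii).
\end{pf}

\subsection{Iteration}

\begin{them}\label{thm:small}
For every $L_0$ there is a neighborhood of the identity in $D_T$ with the
following property. If $W$ is a relation of length at most $L_0$, with entries in
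this neighborhood and with $\gv(W)=0$, then $c(z(W))=0$.
\end{them}
\begin{pf}
Let the neighborhood $U$ of \eqref{eq:cocycle} contain
$\{\|g\|_{r_1}\leq\theta_1\}$. Choose
$r_0\geq\max(100r_1,\ 115C_1/\gamma)$; we may assume $C_1\geq1$. Let $\eps_0$ be
small, and let the entries of $W_0=W$ have $C^{r_0}$-norm at most $\eps_0$. We
construct relations $W_j$ and chains $y_j$ with
$$z(W_j)-z(W_{j+1})=\del y_j$$
by applying Proposition~\ref{prop:step} with $\eps=\eps_j$. We attach the index
$j$ to the quantities associated with $W_j$ and $\eps_j$.

We must check that the hypotheses persist. Since $\gv$ is a cocycle,
$\gv(W_{j+1})=\gv(W_j)=0$. Assume that $B_{r_0,j}\leq\eps_j^{-20}$ and
$L_j\leq\eps_j^{-\gamma}$. For $\eps_0$ small, \eqref{eq:jackson} gives
$\Lambda_j\leq\eps_j^{-23/r_0}$. In particular $K_j\leq\eps_j^{-\gamma}$, so the
proposition applies. It yields
$$B_{r_0,j+1}\leq\eps_j^{-4}B_{r_0,j}\leq\eps_{j+1}^{-20},\qquad
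L_{j+1}\leq L_j\,\eps_j^{-\gamma/5}\leq\eps_{j+1}^{-\gamma}.$$
So the construction continues indefinitely.

Now let $r$ be arbitrary. We have $B_{r,j+1}\leq C_r\eps_j^{-3}B_{r,j}$ and
$\prod_{i<j}\eps_i^{-1}\leq\eps_j^{-5}$. Hence
$$B_{r,j}\leq C_r^j\,\eps_j^{-15}B_{r,0}=O(\eps_j^{-20}).$$
The point is that the exponent does not depend on $r$. By \eqref{eq:jackson},
$K_j^r=O(\eps_j^{-22})$ for every $r$, so $\Lambda_j$ is slow. For every
$\theta>0$ we thus have $L_{j+1}\leq L_j\eps_j^{-\theta}$ for large $j$, which
implies $L_j=O(\eps_j^{-5\theta})$. So $L_j$ is slow, and so is the number of
terms of $y_j$.

The entries of $y_j$ and $z(W_j)$ have $C^0$-norm at most $\eps_j^{1/2}$, and
$C^{100r}$-norm $O(\eps_j^{-23})$. By interpolation, their $C^r$-norms are
$O(\eps_j^{1/4})$. Thus both sequences are negligible, and
Theorem~\ref{thm:sum} shows that $c(z(W_j))=0$ for large $j$.

For $r=r_1$, the implied constant in the last estimate depends only on $n$ and
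$r_0$, because $100r_1\leq r_0$. So if $\eps_0$ is small enough, the entries of
all the $y_j$ lie in $U$. By \eqref{eq:cocycle}, $c(z(W_j))$ is then independent
of $j$.
\end{pf}

\section{Classification of Central Extensions}\label{sec:class}

We now combine the preceding results, and then describe the consequences for
gerbes and for foliations.

\subsection{The second homology group}

When $n=1$ the group $\Diff_c(\rr)$ is contractible. So
$A=H_2(\Diff_c(\rr)^\delta)$, and $\gv$ defines a homomorphism $A\to\rr$. Under
Theorem~\ref{thm:MT} it is a nonzero multiple of the Godbillon--Vey invariant,
and it is onto \cite{Th72,Bott,Ghys}. We need relations with a prescribed value
of $\gv$.

\begin{lem}\label{lem:thurston}
Let $n=1$. For small $t\in\rr$ there is a relation $W_t$ in $D_T$ of length $4$
with $\gv(W_t)=t$, whose entries tend to the identity as $t\to0$.
\end{lem}
\begin{pf}
For $k=1,2$, the vector fields $1$, $\cos2\pi kx$ and $\sin2\pi kx$ generate a
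subgroup $G_k\subset D_T$ isomorphic to the universal cover of $SL_2(\rr)$. It
contains the translations $R_s$. The elements $a_1,a_2$ in the proof of
Proposition~\ref{prop:perfect} can be chosen arbitrarily close to $1$. Hence, for
small $s$, $R_s$ is the value of a word $U_k(s)$ of length $2$ in $G_k$, whose
entries tend to the identity as $s\to0$.

Let $D_T\times\rr$ be the central extension defined by $\gv$. Over $G_k$ it is an
extension of Lie groups, so it has a smooth splitting $\sigma_k$. The cocycle
vanishes on translations, so $\sigma_k(R_s)=(R_s,\kappa_ks)$ for some constant
$\kappa_k$. The Lie algebra cocycle is $2\omega$. For $u=\cos2\pi kx$ and
$v=\sin2\pi kx$ we have $[u,v]=-2\pi k$ and $2\omega(u,v)=(2\pi k)^3$. Therefore
$\kappa_k=-(2\pi k)^2$.

The product of the commutators of lifts of the entries of $U_k(s)$ is
$\sigma_k(R_s)$. So the relation $U_1(s)U_2(-s)$ has
$\gv=(\kappa_1-\kappa_2)s=12\pi^2s$. Take $s=t/12\pi^2$.
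\end{pf}

We can now prove our main result.

\begin{them}\label{thm:main}
For $n\geq2$ we have $H_2(\Bb\Diff_c(\rr^n))=0$. For $n=1$, the homomorphism
$\gv:H_2(\Bb\Diff_c(\rr))\to\rr$ is an isomorphism.
\end{them}
\begin{pf}
Let $X=D_{[1/4,3/4]}$. The identity map of $X$ is an element $g$ of the perfect
group $\NN_{(0,1)}(X)$. So there is a $2$-chain $h(g)$ in this group with
$\del h(g)=[g]$. Then
$$\zeta(f,g)=[f|g]-h(f)-h(g)+h(fg)$$
is a $2$-cycle in $\NN_{(0,1)}(X^2)$. By Hopf's formula it is homologous to
$z(W)$ for a relation $W$ in this group, of some length $L_0$. Evaluate at a pair
$(f,g)$ close to the identity. We obtain a relation $W(f,g)$ of length $L_0$,
whose entries tend to the identity with $f$ and $g$. By
Proposition~\ref{prop:Z}(ii),
\begin{equation}\label{eq:gen}
\cl\big(\zeta(f,g)\big)=\cl\big(z(W(f,g))\big)=c\big(z(W(f,g)^\per)\big).
\end{equation}
If $\sum\pm[f|g]$ is a cycle, then it equals $\sum\pm\zeta(f,g)$. So by
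Lemma~\ref{lem:small}(i), the classes \eqref{eq:gen} generate $A$, even if $f$
and $g$ are confined to an arbitrarily small neighborhood of the identity.

Let $n\geq2$. Theorem~\ref{thm:small} shows that these generators vanish, so
$A=0$. The cylinder $Y$ embeds in $\rr^n$, as a tubular neighborhood of a torus.
Choose embeddings $\rr^n\to Y\to\rr^n$ whose composition preserves orientation.
The composition is isotopic to the identity. Hence the identity of
$H_2(\Bb\Diff_c(\rr^n))$ factors through $A$, and this group is zero.

Let $n=1$. For small $t$ put $\chi(t)=c(z(W_t))$. Applying
Theorem~\ref{thm:small} to $W_tW_{-t}$ and to $W_sW_tW_{-s-t}$, we find that
$\chi(s+t)=\chi(s)+\chi(t)$ for small $s$ and $t$. So $\chi$ extends to a
homomorphism $\rr\to A$. Let $a$ be one of the generators \eqref{eq:gen}, and put
$t=\gv(a)=\gv(W(f,g)^\per)$. This number tends to $0$ as $f$ and $g$ tend to the
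identity. Applying Theorem~\ref{thm:small} to $W(f,g)^\per\,W_{-t}$ gives
$a=\chi(t)$. Thus $\chi\circ\gv$ is the identity of $A$, and $\gv$ is injective.
Its surjectivity is Thurston's theorem, recalled above.
\end{pf}

Together with Theorem~\ref{thm:MT}, this gives the following.

\begin{cor}\label{cor:haefliger}
For $n\geq2$, the space $\BG_n$ is $(n+2)$-connected. In particular, the
Haefliger--Thurston conjecture holds in codimension two. The Godbillon--Vey
invariant $\pi_3(\BG_1)\to\rr$ is an isomorphism.
\end{cor}

\subsection{Gerbes over stacks of flat bundles}

For a discrete group $G$, the $S^1$-gerbes over the stack $BG$ correspond to the
$S^1$-central extensions of $G$ \cite[\S4.2]{BX}. They are therefore classified
by $\Hom(H_2(G),S^1)$.

\begin{cor}\label{cor:gerbes}
Let $M$ be a closed manifold of dimension at least $2$.

(i) The map $H_k(B\Diff(M)^\delta)\to H_k(B\Diff(M))$ is bijective for $k\leq2$
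and onto for $k=3$.

(ii) The $S^1$-gerbes over the stack of flat $M$-bundles are classified by
$H^2(B\Diff(M),\rr/\zz)$.

(iii) The universal cover of $\Diff(M)_0$ is the universal central extension of
the abstract group $\Diff(M)_0$.
\end{cor}
\begin{pf}
By Corollary~\ref{cor:haefliger}, the space of sections in Theorem~\ref{thm:MT}
is $2$-connected. So $\Bb\Diff(M)$ is connected and has $H_1=H_2=0$. The Serre
spectral sequence gives (i), and (ii) follows. The fundamental group of
$\Bb\Diff(M)$ is the universal cover of $\Diff(M)_0$. This group therefore also
has $H_1=H_2=0$, which characterizes the universal central extension.
\end{pf}

For example, let $M$ be an oriented surface of genus at least $2$. Then
$\Diff(M)_0$ is contractible \cite{EE}, so as an abstract group it has no
nontrivial central extension. Every central extension of the abstract group
$\Diff_+(M)$ is pulled back from the mapping class group.

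\begin{cor}
The Euler class and the cocycle $\gv$ give an isomorphism
$H_2(\Diff_+(S^1)^\delta)\cong\zz\oplus\rr$. The universal central extension of
the abstract group $\Diff_+(S^1)$ is the simply connected Bott--Virasoro group.
\end{cor}
\begin{pf}
The space $\Bb\Diff_+(S^1)$ has the homology of the free loop space of $\BG_1$.
This loop space is simply connected, with $\pi_2=\pi_3(\BG_1)=\rr$, detected by
$\gv$. Since $B\Diff_+(S^1)\simeq\cc P^\infty$, the Serre spectral sequence gives
an exact sequence $0\to\rr\to H_2(\Diff_+(S^1)^\delta)\to\zz\to0$. The map to
$\zz$ is the Euler class, and $\gv$ splits the sequence. The group
$\Diff_+(S^1)$ is perfect, so the extension defined by these two classes is
universal.
\end{pf}

\subsection{Foliations}

\begin{cor}
Two transversely oriented codimension one foliations of closed oriented
$3$-manifolds are cobordant if and only if they have the same Godbillon--Vey
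number.
\end{cor}
\begin{pf}
By Thurston's existence theorem \cite{Th76}, the cobordism group of such
foliations is $H_3(\BG_1)=\pi_3(\BG_1)$; see \cite{Ghys}. Apply
Corollary~\ref{cor:haefliger}.
\end{pf}

\begin{cor}
Every $3$-plane field on a closed manifold is homotopic to the tangent field of
a foliation. Every plane field on a closed manifold of dimension at most $5$ has
this property.
\end{cor}
\begin{pf}
In codimension one this is proved in \cite{Th76}. In codimension $n\geq2$, a
plane field is homotopic to a foliation as soon as the classifying map of its
normal bundle lifts from $BO(n)$ to $B\Gamma_n$ \cite{Th74b}. On a manifold of
dimension at most $n+3$, the obstructions to such a lift have coefficients in
$\pi_k(\BG_n)$ with $k\leq n+2$. These groups vanish by
Corollary~\ref{cor:haefliger}.
\end{pf}

\begin{rmk}
The restriction to degree two is essential in Step 5 of the proof of
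Proposition~\ref{prop:step}. There the identity \eqref{m7} halves the large
entry of a symbol, and the extra symbol it creates has no large entry. For a
simplex with one large entry and two small ones, we know no substitute which
keeps the number of terms slow. It would be interesting to find one, since this
seems to be the main obstacle to treating the remaining degrees of the
Haefliger--Thurston conjecture by the same method.
\end{rmk}

\end{document}
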